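# Commuting Hecke operators over two-dimensional regular local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Braverman, Kazhdan and Polishchuk proved that the small Hecke algebra of a split reductive group $G$ over $(O/\varpi^N)[[t]]$ is commutative if $[G,G]$ is simply connected and the residue characteristic avoids certain primes. They conjectured an analogue over $O[t]/(t^N)$ for $O$ of characteristic zero. We remove both hypotheses and prove the analogue. Both results are special cases of one theorem. Let $R$ be a complete two-dimensional regular local ring with finite residue field, and let $A=R/(h)$. To every coweight-valued divisor $D$ on $\operatorname{Spec}R$ prime to $h$ we attach a Hecke operator $T_D$ over $A$, and we prove $T_DT_{D'}=T_{D+D'}$. The proof is purely local. It also gives the adjoints of these operators and an explicit formula for the generators of the small Hecke algebra.

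## 1. Introduction

Let $G$ be a split connected reductive group over $\mathbb Z$, with Lie algebra $\mathfrak g$ and Borel subgroup $B=\mathsf TU$. Let $\Lambda^+$ be the monoid of dominant coweights, $\rho$ the half-sum of the positive roots, and $w_0$ the longest element of the Weyl group.

Let $A$ be a one-dimensional complete Cohen–Macaulay local ring with finite residue field, and let $Q$ be its total ring of fractions. Then $G(A)$ is compact and open in $G(Q)$. Let $\mathcal H(G,A)$ be the convolution algebra of compactly supported $G(A)$-biinvariant measures on $G(Q)$. Its unit $e$ is the Haar probability measure of $G(A)$, and it has the involution $\mu^*(E)=\overline{\mu(E^{-1})}$. It is commutative if $A$ is a discrete valuation ring, but not in general.

### 1.1. Known results

Let $K$ be a non-archimedean local field with ring of integers $O$ and uniformizer $\varpi$.

Braverman and Kazhdan [BK1] constructed commuting elements $h^\lambda$, $\lambda\in\Lambda^+$, in a Hecke algebra of $G(K((t)))$ at the critical level. Braverman, Kazhdan and Polishchuk [BKP] reduce these elements modulo $\varpi^N$ at each point $t=a$, $a\in\varpi O$. The reductions generate the *small Hecke algebra*, a subalgebra of $\mathcal H(G,(O/\varpi^N)[[t]])$. The best result on it that I know is the following.

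> **[BKP, Theorem 3.10].** The small Hecke algebra is commutative, provided that $[G,G]$ is simply connected and that, over the residue field, the centre of $\mathfrak g$ equals $\operatorname{Lie}Z_G^0$ and the order of $Z_G/Z_G^0$ is invertible.

This excludes, for example, $\mathrm{PGL}_n$, and $\mathrm{SL}_n$ when the residue characteristic divides $n$. The proof is global, and the operators are described explicitly only for minuscule $\lambda$. An earlier local result for $\mathrm{GL}_2$ is [BKP2, Theorem 2.6].

In [BKP, Remark 1.4] it is conjectured that the small Hecke algebras of the pairs $G(O[t]/t^N)\subset G(K[t]/t^N)$ are commutative when $\operatorname{char}K=0$. Kazhdan and Yom Din [KY] proved this for $G=\mathrm{PGL}_2$ and $N=2$.

For a curve over the field $K$ there are also commuting operators on half-densities on $\mathrm{Bun}_G$, attached to coweight-valued divisors supported at separable points; see [BK2] and [BK3, §1.2]. Over finite rings, the naive operators attached to non-simple divisors need not commute [BKP2, §2].

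### 1.2. New results

Let $(R,\mathfrak m)$ be a complete regular local ring of dimension two whose residue field is finite, with $q$ elements. The characteristic of $R$ is arbitrary. A *prime* $x=(f_x)$ always means a prime ideal of height one. We call $x$ *regular* if $R/x$ is a discrete valuation ring.

A *coloured divisor* is a finite sum $D=\sum_x\lambda_x\cdot x$ with $\lambda_x\in\Lambda^+$. Put $D^*=\sum_x(-w_0\lambda_x)\cdot x$. We say that $D$ is *prime to* $h\in R$ if $\lambda_x=0$ whenever $h\in x$.

**Theorem A.** *Let $G$ be any split connected reductive group, let $0\ne h\in\mathfrak m$, and put $A=R/(h)$. The probability measures $T_D\in\mathcal H(G,A)$, defined in (6.1) for all coloured divisors $D$ prime to $h$, have the following properties.*

1. *$T_D*T_{D'}=T_{D+D'}$. In particular, all the $T_D$ commute.*
2. *$T_D^*=T_{D^*}$.*
3. *If $x=(f)$ is regular, then $T_{\lambda\cdot x}$ is given by the explicit formula (6.2), and depends only on $A$, $fA$ and $\lambda$. For minuscule $\lambda$ it is the uniform measure on $G(A)\lambda(f)G(A)$.*
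4. *Let $R=O[[t]]$, $h=\varpi^N$ and $a\in\varpi O$. Then $T_{\lambda\cdot(t-a)}$ is, up to a nonzero scalar, the generator of the small Hecke algebra attached to $\lambda$ and $a$.*

The definition in [BKP] assumes that $[G,G]$ is simply connected. It extends directly to all $G$ (see §8), and (4) holds for this extension.

Generators for the pair $G(O[t]/t^N)\subset G(K[t]/t^N)$ are not written down in [BKP]. We take $R=O[[t]]$ and $h=t^N$, and define the small Hecke algebra of this pair to be generated by the $T_{\lambda\cdot(f)}$ with $f\equiv\varpi\pmod t$. This agrees with both existing definitions:

* If $\operatorname{char}K>0$, it is the algebra of [BKP] after exchanging $t$ and $\varpi$, by (4) and Weierstrass preparation.
* If $G=\mathrm{PGL}_2$ and $N=2$, it is the algebra of [KY], by (1) and (3).

**Corollary B.** *For every split connected reductive $G$, every non-archimedean local field $K$ and every $N\geq1$, the small Hecke algebras over $(O/\varpi^N)[[t]]$ and over $O[t]/(t^N)$ are commutative and stable under the involution.*

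Theorem A goes beyond Corollary B in two ways.

First, $A$ may be any plane curve singularity, reduced or not. This includes the completed local rings of $\mathcal C\otimes O/\varpi^N$ at closed points, for a regular model $\mathcal C$ of a curve with arbitrarily bad reduction.

Second, even for $A=(O/\varpi^N)[[t]]$, the divisor $D$ may involve any closed points of the open unit disc over $K$, including ramified and inseparable ones. This really enlarges the algebra. The small Hecke algebra is finitely generated, by (1), (3) and (4). But for $G=\mathrm{GL}_n$ and $N\ge2$, the determinant maps the span of all the $T_D$ onto $\mathbb C[Q^\times/A^\times]$. This algebra is not finitely generated, because the image of $1+\varpi^{N-1}Q$ in $Q^\times/A^\times$ is an infinite torsion group.

The class of rings in Theorem A is optimal in the following sense.

**Proposition C.** *Let $(A,\mathfrak n)$ be any one-dimensional complete Cohen–Macaulay local ring with finite residue field. For a non-zero-divisor $f\in\mathfrak n\setminus\mathfrak n^2$, let $E_f$ be the uniform probability measure on $\mathrm{GL}_2(A)\operatorname{diag}(f,1)\mathrm{GL}_2(A)$. The $E_f$ commute pairwise if and only if $A$ has the form $R/(h)$ of Theorem A.*

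### 1.3. Method

We characterize a measure on the set of modifications of type $D$ of a $G$-bundle on $\operatorname{Spec}R$ by its Jacobian under an adelic group. This Jacobian is the square root of an elementary volume cocycle. The identity $T_DT_{D'}=T_{D+D'}$ then follows from the cocycle property and uniqueness.

The square root is the critical level of [BK1]. The cocycle is a concrete form of the central extension by Haar measures, and of its splitting around a point of a surface, studied by Osipov [Os]. Finiteness of the measures is proved by a rank-one reduction in the style of Gindikin and Karpelevich. None of the commutativity results above is used.

## 2. Preliminaries

Let $F=\operatorname{Frac}R$. Let $R_x$ be the localization at $x$ and $\kappa_x$ its residue field. We write $R_x/x^n$ for $R_x/f_x^nR_x$.

### 2.1. Locally compact modules

Let $W=\bigoplus_xW_x$ be a finite sum of $R_x$-modules of finite length. Call a finitely generated $R$-submodule $M\subset W$ *full* if $M_x=W_x$ for all $x$.

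Two full submodules are commensurable, since a finitely generated $R$-module supported at $\mathfrak m$ is finite. As $R$ is complete, the full submodules form a basis of compact open subgroups for a second countable locally compact topology on $W$. We put $[M:M']=\operatorname{vol}(M)/\operatorname{vol}(M')$ for any Haar measure on $W$.

In particular, $R_x/x^n$ is a locally compact ring and $\kappa_x$ is a local field. Let $|\cdot|_x$ be its normalized absolute value. Multiplication by $a\in R_x^\times$ scales Haar measure on $R_x/x^n$ by $|a|_x^n$.

### 2.2. Homogeneous spaces

A Borel isomorphism $g:(S,m)\to(S',m')$ *has Jacobian* $c$ if $m'(gE)=\int_Ec\,dm$ for all Borel sets $E$.

Let $H$ be a second countable locally compact group and $H'$ a closed subgroup. Let $s_0$ be the base point of $S=H/H'$. We use the following standard facts [Fo, §2.6].

**(H1)** There is a nonzero Radon measure on $S$ for which the Jacobian $c(g,s)$ of the action is positive and continuous on $H\times S$. Its null sets are those whose preimage in $H$ is Haar-null.

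**(H2)** Two such measures differ by a positive continuous density. Hence the Jacobian determines the measure up to a scalar, and the character $\delta=c(\cdot,s_0)$ of $H'$ is independent of the measure.

**(H3)** Every positive continuous cocycle $c_1$ with $c_1(\cdot,s_0)|_{H'}=\delta$ is the Jacobian of such a measure. To see this, multiply the measure of (H1) by the function $gs_0\mapsto c_1(g,s_0)/c(g,s_0)$.

### 2.3. Bundles and their modifications

Let $\mathbf G$ be the restricted product, over all primes $x$, of copies of $G(F)$ with respect to the subgroups $G(R_x)$. Put
$$\mathbf K=\prod_xG(R_x),\qquad \mathbf U=\prod_xU(R_x),\qquad \mathcal B=\mathbf G/\mathbf K .$$
Let $o\in\mathcal B$ be the base point, and embed $G(F)$ diagonally in $\mathbf G$.

**Lemma 2.1.** *We have $\mathbf G=G(F)\mathbf K$ and $G(F)\cap\mathbf K=G(R)$. Thus $\mathcal B=G(F)/G(R)$.*

*Proof.* The second equality holds because $G$ is affine and $R=\bigcap_xR_x$.

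The punctured spectrum of $R$ is a Dedekind scheme whose closed points are the primes $x$. By gluing, an element $g\in\mathbf G$ defines a $G$-torsor on it with a generic trivialization. A torsor under a reductive group on the punctured spectrum of a two-dimensional regular local ring extends to the whole spectrum [CS, Théorème 6.13]. The extension is trivial, by Lang's theorem and Hensel's lemma. A section of it is an element $\gamma\in G(F)$ with $\gamma\in g_xG(R_x)$ for all $x$. ∎

For $D=\sum\lambda_x\cdot x$ put
$$\tau=\tau_D=(\lambda_x(f_x))_x,\qquad S_D=\mathbf K\tau o,\qquad \mathbf K^D=\mathbf K\cap\tau\mathbf K\tau^{-1}.$$
For $P=go$ put $S_D(P)=gS_D$.

Choose a finite set $\Sigma$ of primes containing the supports of the divisors under discussion. Put
$$d=\prod_{x\in\Sigma}f_x,\qquad \mathbf K_n=\prod_{x\in\Sigma}G(R_x/x^n),\qquad N_n=\ker(\mathbf K\twoheadrightarrow\mathbf K_n).$$
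The group $\mathbf K_n$ is locally compact. By smoothness of $G$, the image of $G(R)$ in it is the compact open subgroup $G(R/d^n)$.

We use the standard structure theory of split groups over discretely valued fields [BT], in particular the following two facts.

**(S1)** The $x$-component of $\mathbf K^D$ is generated by $\mathsf T(R_x)$ and the root subgroups $U_{-\alpha}(R_x)$ and $U_\alpha(f_x^{\langle\alpha,\lambda_x\rangle}R_x)$, for $\alpha>0$.

**(S2)** For $x\in\Sigma$ and $n\geq 1$, the $x$-component of $N_n$ is the product, with unique factorization, of the level-$n$ congruence subgroups of $\mathsf T$ and of the root subgroups.

For large $n$ we have $N_n\subset\mathbf K^D$. Moreover $\mathbf K^D/N_n$ is closed in $\mathbf K_n$, since in a faithful representation it is defined by divisibility conditions on matrix entries. So $S_D$ is a homogeneous space of $\mathbf K_n$. Its topology does not depend on $\Sigma$ or $n$, and its $G(R)$-orbits are compact and open. We transport this topology to each $S_D(P)$.

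The big cell $U\mathsf TU^-$ is open and conull in $\mathbf K_n$. By (S1), its image in $S_D$ is
$$S_D^\circ=\mathbf U\tau o\cong\mathbf U/\tau\mathbf U\tau^{-1}.$$
Hence $S_D^\circ$ is open and conull in $S_D$.

## 3. The volume cocycle

A *lattice* is a family $L=(L_x)$ of $R_x$-lattices in $\mathfrak g(F)$ with $L_x=\mathfrak g(R_x)$ for almost all $x$. The group $\mathbf G$ acts on lattices by the adjoint action. Put $L_o=(\mathfrak g(R_x))_x$ and $L_{go}=gL_o$.

The $R$-module $H^0(L)=\bigcap_xL_x$ is finitely generated, and its localization at $x$ is $L_x$. So, for $L\supset L'$,
$$M(L,L'):=H^0(L)/H^0(L')$$
is a full submodule of $L/L':=\bigoplus_xL_x/L'_x$. For $g\in\mathbf G$ define
$$j(g;L,L')=[\,gM(L,L'):M(gL,gL')\,].$$

For $L\supset L'\supset L''$ the sequence
$$0\to M(L',L'')\to M(L,L'')\to M(L,L')\to0$$
is exact. Hence $j(g;L,L'')=j(g;L,L')\,j(g;L',L'')$. We may therefore define, for arbitrary lattices $L$ and $L'$,
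$$j(g;L,L')=j(g;L,L'')/j(g;L',L''),$$
where $L''$ is any lattice contained in both. For $P,P'\in\mathcal B$ write $j(g;P,P')=j(g;L_P,L_{P'})$.

The following properties are immediate from the definition.

**(J1)** $j(g;L,L'')=j(g;L,L')\,j(g;L',L'')$.

**(J2)** $j(gg';L,L')=j(g;g'L,g'L')\,j(g';L,L')$.

**(J3)** $j(\gamma;L,L')=1$ for $\gamma\in G(F)$, because $H^0(\gamma L)=\gamma H^0(L)$.

**(J4)** If $L\supset L'$ are both fixed by $g$, then $j(g;L,L')$ is the factor by which $g$ scales Haar measure on $L/L'$.

**Lemma 3.1.** *For large $n$, the function $j(k;o,P)$ on $\mathbf K\times S_D$ descends to a locally constant cocycle on $\mathbf K_n\times S_D$.*

*Proof.* Choose $r$ such that $d^rL_o\subset L_P\subset d^{-r}L_o$ for all $P\in S_D$, and compute with $L''=d^rL_o$. The value depends on $k$ only through its action on $d^{-r}L_o/d^rL_o$, which factors through $\mathbf K_{2r}$. By (J2), the function is a cocycle and
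$$j(k;o,k'\tau o)=j(kk';o,\tau o)/j(k';o,\tau o).$$
By (J2) and (J3), the function $k\mapsto j(k;o,\tau o)$ is left invariant under the open subgroup $G(R/d^n)$. So it is locally constant. ∎

## 4. Critical measures

**Definition.** A nonzero Radon measure on $S_D$ is *critical* if every $k\in\mathbf K$ acts with Jacobian $P\mapsto j(k;o,P)^{1/2}$.

**Proposition 4.1.** *A critical measure $m_D$ on $S_D$ exists. It is unique up to a scalar and is $G(R)$-invariant.*

*Proof.* Uniqueness follows from (H2), and invariance from (J3). By (H3), existence amounts to the equality $j(\cdot\,;o,\tau o)=\delta^2$ of continuous positive characters of $\mathbf K^D/N_n$.

The root subgroups are unions of compact subgroups, so both characters are trivial on them. By (S1), it remains to compare the characters on $t\in\prod_x\mathsf T(R_x)$.

By (H2), we may compute $\delta(t)$ using the $\mathbf U$-invariant measure on the open subset $S_D^\circ=\mathbf U/\tau\mathbf U\tau^{-1}$. Filtering $U$ by the heights of roots gives
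$$\delta(t)=\prod_x\prod_{\alpha>0}|\alpha(t_x)|_x^{\langle\alpha,\lambda_x\rangle}.$$

Put $L''=L_o\cap\tau L_o$. The module $L_o/L''$ is the sum, over $x$ and $\alpha>0$, of modules of length $\langle\alpha,\lambda_x\rangle$ on which $t$ acts by $\alpha(t_x)$. The module $\tau L_o/L''$ has the same description with $\alpha(t_x)^{-1}$ in place of $\alpha(t_x)$. By (J4),
$$j(t;o,\tau o)=\delta(t)/\delta(t)^{-1}=\delta(t)^2.\qquad∎$$

Whenever $m_D$ is finite, we normalize it to have mass one. We show in §5 that it is always finite.

For $P=\gamma o$ with $\gamma\in G(F)$, put $m_{D,P}=\gamma_*m_D$. This is a well-defined measure on $S_D(P)$, by Lemma 2.1 and $G(R)$-invariance.

**Lemma 4.2.** *Every $g\in\mathbf G$ maps $(S_D(P),m_{D,P})$ to $(S_D(gP),m_{D,gP})$ with Jacobian $P'\mapsto j(g;P,P')^{1/2}$.*

*Proof.* Write $P=\gamma o$ and $gP=\gamma'o$ with $\gamma,\gamma'\in G(F)$. Then $k=\gamma'^{-1}g\gamma$ lies in $\mathbf K$. The Jacobian at $P'$ is $j(k;o,\gamma^{-1}P')^{1/2}$, which equals $j(g;P,P')^{1/2}$ by (J2) and (J3). ∎

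**Proposition 4.3.** *Suppose that $m_D$ and $m_{D'}$ are finite. For every $P\in S_D$, the measure $m_{D',P}$ is concentrated on $S_{D+D'}$. The measure $m_{D+D'}$ is finite, and*
$$m_{D+D'}=\int_{S_D}m_{D',P}\;dm_D(P).$$

*Proof.* Put $\tau=\tau_D$ and $\tau'=\tau_{D'}$. By (S1), $\mathbf K^{D+D'}\subset\mathbf K^D$. So there is a continuous $\mathbf K$-equivariant map $p:S_{D+D'}\to S_D$ with $p(\tau\tau'o)=\tau o$.

The fibre $Y=p^{-1}(\tau o)=\mathbf K^D\tau\tau'o$ is contained in $S_{D'}(\tau o)$. The inclusion is continuous, because conjugation by $\tau^{-1}$ induces a continuous homomorphism $\mathbf K^D/N_{n'}\to\mathbf K_n$ for $n'\gg n$. Since $Y$ is $\sigma$-compact, the inclusion is a Borel isomorphism onto its image.

Since $\tau\mathbf U\tau^{-1}\subset\mathbf K^D$, the fibre $Y$ contains the conull subset $\tau S_{D'}^\circ$ of $S_{D'}(\tau o)$. Thus $m_{D',\tau o}$ is a probability measure on $Y$. Applying Lemma 4.2 to elements of $\mathbf K$, we see that each $m_{D',P}$ is a probability measure on $p^{-1}(P)$, depending measurably on $P$.

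So $\mu=\int m_{D',P}\,dm_D(P)$ is a probability measure on $S_{D+D'}$. Let $k\in\mathbf K$, $P'\in S_{D+D'}$ and $P=p(P')$. The Jacobian of $k$ for $\mu$ at $P'$ is the product of the Jacobians on the base and on the fibre. By Lemma 4.2 and (J1), it equals
$$j(k;o,P)^{1/2}\,j(k;P,P')^{1/2}=j(k;o,P')^{1/2}.$$
Hence $\mu$ is critical, and the result follows from uniqueness. ∎

## 5. Finiteness

**Theorem 5.1.** *Every critical measure is finite.*

By Proposition 4.3 we may assume that $D=\lambda\cdot x$. Write $f=f_x$, $\mathcal O=R_x$ and $\kappa=\kappa_x$.

### 5.1. Regular primes

Assume that $\mathfrak o=R/x$ is a discrete valuation ring. In this subsection all lattices are standard away from $x$, and $G(F)$ acts **in the component $x$ only**. For the subgroup $\Gamma=G(R[1/f])$, this action on such lattices agrees with the diagonal one. Hence $j(\gamma;\cdot,\cdot)=1$ for $\gamma\in\Gamma$.

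**Chambers.** Let $I\subset G(\mathcal O)$ and $\mathfrak i\subset\mathfrak g(\mathcal O)$ be the preimages of $B(\kappa)$ and of its Lie algebra. Lemma 2.1 gives $G(F)=\Gamma\,G(\mathcal O)$. Together with the Iwasawa decomposition $G(\kappa)=G(\mathfrak o)B(\kappa)$, this gives $G(F)=\Gamma I$.

A *chamber* is a coset $C=gI$. Put $\mathfrak i_C=g\mathfrak i$ and $L_C=gL_o$.

A real weight $\chi$ defines a positive character $|\chi|$ of $I$ through the map $I\to\mathsf T(\kappa)$. This character is trivial on $\Gamma\cap I$, which maps into $\mathsf T(\mathfrak o)$. For $g\in G(F)$ and $C=\gamma I$ with $\gamma\in\Gamma$, write $g\gamma=\gamma'b$ with $\gamma'\in\Gamma$ and $b\in I$. Then
$$|\chi|(g,C):=|\chi|(b)$$
is well defined. By (J2), $j(g;L_C,\mathfrak i_C)=j(b;L_o,\mathfrak i)$. So (J4) gives
$$j(g;L_C,\mathfrak i_C)=|\rho|(g,C)^{-2}.\tag{5.1}$$

**Panels.** The affine root $\alpha+n$ corresponds to the subgroup $U_\alpha(f^n\mathcal O)$. Let $a=\alpha+n$ be a simple affine root for $I$. Let $\varphi_\alpha:\mathrm{SL}_2\to G$ be the root homomorphism, and put
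$$\varphi_a\begin{pmatrix}y_{11}&y_{12}\\y_{21}&y_{22}\end{pmatrix}=\varphi_\alpha\begin{pmatrix}y_{11}&f^ny_{12}\\f^{-n}y_{21}&y_{22}\end{pmatrix},\qquad \dot s_a=\varphi_a\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Note that $\varphi_a(\mathrm{SL}_2(R))\subset\Gamma$.

Let $J=I\cup I\dot s_aI$ be the corresponding parahoric subgroup. It stabilizes the lattice $\mathfrak p=\mathfrak i+f^{-n}\mathfrak g_{-\alpha}(\mathcal O)$. Its reductive quotient has maximal torus $\mathsf T$ and roots $\pm\alpha$. We have $J/I=\mathbb P^1(\kappa)$, on which $\varphi_a(\mathrm{SL}_2(R))$ acts transitively through $\mathrm{SL}_2(\mathfrak o)$. Since $\Gamma\cap I=U(R)\mathsf T(R)U^-(fR)$, the group
$$\Gamma\cap J=\varphi_a(\mathrm{SL}_2(R))\,(\Gamma\cap I)$$
acts on $\mathbb P^1(\kappa)$ through $\mathrm{PGL}_2(\mathfrak o)$.

Therefore each *$a$-panel* $\Pi=\gamma J/I$, $\gamma\in\Gamma$, inherits from $\mathbb P^1(\kappa)$ the uniform probability measure $dC$ and the metric
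$$\operatorname{dist}(v,w)=\frac{|v\wedge w|}{\|v\|\,\|w\|}.$$
The group $\Gamma$ preserves these structures.

Any $g\in G(F)$ maps $\Pi$ to $g\Pi$ by a projective transformation. Let $g'(C)$ be its Jacobian for the uniform measures. For a matrix $g$ this Jacobian is $|\det g|\,\|v\|^2/\|gv\|^2$. Hence
$$\operatorname{dist}(gC,gC')^2=g'(C)\,g'(C')\operatorname{dist}(C,C')^2,\qquad g'(C)=|\alpha|(g,C)^{-1}.\tag{5.2}$$
As in (5.1), we have $j(g;\gamma\mathfrak p,\mathfrak i_C)=|\alpha|(g,C)^{-1}$ for every $C\in\Pi$. By (J1),
$$j(g;\mathfrak i_C,\mathfrak i_{C'})=g'(C')/g'(C)\qquad(C,C'\in\Pi).\tag{5.3}$$

For $z\ge1$, let $\sigma_C^z$ be the measure $\operatorname{dist}(C,C')^{z-1}dC'$ on $\Pi\setminus\{C\}$. Its mass is positive, at most one, and independent of $C$.

**Lemma 5.2.** *Let $\chi$ be a real weight with $z=\langle\chi,\alpha^\vee\rangle\ge1$. The map $g:(\Pi,\sigma_C^z)\to(g\Pi,\sigma^z_{gC})$ has Jacobian*
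$$C'\longmapsto j(g;\mathfrak i_C,\mathfrak i_{C'})^{1/2}\;\frac{|s_\alpha\chi|(g,C')}{|\chi|(g,C)}.$$

*Proof.* By (5.2), the Jacobian is
$$\big(g'(C)g'(C')\big)^{(z-1)/2}g'(C')=\Big(\frac{g'(C')}{g'(C)}\Big)^{1/2}\big(g'(C)g'(C')\big)^{z/2}.$$
The first factor on the right is given by (5.3).

Write $\chi=\chi^0+\frac z2\alpha$. Then $s_\alpha\chi=\chi^0-\frac z2\alpha$ and $\langle\chi^0,\alpha^\vee\rangle=0$. So $|\chi^0|$ extends to a character of $J$ that is trivial on $\varphi_a(\mathrm{SL}_2(R))$. It follows that $|\chi^0|(g,C)=|\chi^0|(g,C')$. By (5.2),
$$\frac{|s_\alpha\chi|(g,C')}{|\chi|(g,C)}=\big(g'(C)g'(C')\big)^{z/2}.\qquad∎$$

**Galleries.** Take a reduced expression for $\lambda(f)$ in the extended affine Weyl group. It gives
$$\lambda(f)=\dot s_{a_1}\cdots\dot s_{a_\ell}\,\dot\omega,$$
where $\dot\omega\in\Gamma$ normalizes $\mathsf T$, $I$ and $\mathfrak i$. Let $\alpha_i$ be the vector part of $a_i$. Put
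$$\chi_0=\rho,\qquad\chi_i=s_{\alpha_i}\chi_{i-1},\qquad\beta_i=s_{\alpha_1}\cdots s_{\alpha_{i-1}}\alpha_i,\qquad z_i=\langle\chi_{i-1},\alpha_i^\vee\rangle=\langle\rho,\beta_i^\vee\rangle.$$

The affine roots $s_{a_1}\cdots s_{a_{i-1}}a_i$ are those whose subgroups lie in $I$ but not in $\lambda(f)I\lambda(f)^{-1}$. Since $\lambda$ is dominant, these are the $\beta+n$ with $\beta>0$ and $0\le n<\langle\beta,\lambda\rangle$. Thus every $\beta_i$ is positive, and so $z_i\ge1$.

Put $X_i=I\dot s_{a_1}\cdots\dot s_{a_i}I/I$. There is an $I$-equivariant projection $X_i\to X_{i-1}$. Its fibre over $C$ is the $a_i$-panel through $C$ with $C$ removed. Start from the point $X_0$ and integrate the fibre measures $\sigma_C^{z_i}$ successively. This gives a finite nonzero measure $\sigma$ on $X_\ell$.

The Jacobians of Lemma 5.2 telescope, by (J1). So $b\in I$ acts on $(X_\ell,\sigma)$ with Jacobian
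$$C\longmapsto j(b;\mathfrak i,\mathfrak i_C)^{1/2}\;\frac{|\chi_\ell|(b,C)}{|\rho|(b)}.\tag{5.4}$$

Put $\widetilde C=C\dot\omega\in I\lambda(f)I/I$, so that $\mathfrak i_{\widetilde C}=\mathfrak i_C$. The element $\lambda(f)$ has trivial image in the finite Weyl group. Hence the image of $\dot\omega$ is $\omega=s_{\alpha_\ell}\cdots s_{\alpha_1}$, and $\chi_\ell=\omega\rho$. It follows that $|\chi_\ell|(b,C)=|\rho|(b,\widetilde C)$. By (5.1) and (J1), the expression (5.4) equals
$$\Big(j(b;L_o,\mathfrak i)\;j(b;\mathfrak i,\mathfrak i_{\widetilde C})\;j(b;\mathfrak i_{\widetilde C},L_{\widetilde C})\Big)^{1/2}=j(b;L_o,L_{\widetilde C})^{1/2}.$$

Push $\sigma$ forward by $C\mapsto\widetilde Co$ to $I\lambda(f)o=S_D^\circ$. The resulting finite measure has the same Jacobian under $I$ as $m_D|_{S_D^\circ}$. By (H2), applied to the image of $I$ in $G(\mathcal O/f^n)$, the two measures are proportional. Since $S_D^\circ$ is conull, $m_D$ is finite.

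The construction can be restated as follows. The map $y\mapsto\varphi_a(y)I$ sends the Haar probability measure of $\mathrm{SL}_2(R)$ to the uniform measure on $J/I$, and $\operatorname{dist}(I,\varphi_a(y)I)=|y_{21}|_x$. Since $\Gamma$ preserves the metrics and measures on panels, we obtain:

**Corollary 5.3.** *If $x$ is regular, $m_{\lambda\cdot x}$ is proportional to the image of the measure $\prod_i|(y_i)_{21}|_x^{z_i-1}dy_i$ on $\mathrm{SL}_2(R)^\ell$ under*
$$(y_1,\dots,y_\ell)\longmapsto\varphi_{a_1}(y_1)\cdots\varphi_{a_\ell}(y_\ell)\,\dot\omega\,o .$$

### 5.2. Singular primes

Now let $x$ be arbitrary. The complete domain $R/x$ has finite normalization. So, after finitely many blow-ups of $\operatorname{Spec}R$ at closed points, the strict transform of $\operatorname{Spec}R/x$ is regular [St]. Let $R'$ be the local ring of the blown-up surface at the closed point of this strict transform.

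Then $R'$ is regular of dimension two and has finite residue field. It has a prime $x'$ such that $R'_{x'}=R_x$ and $R'/x'$ is the normalization of $R/x$. Each $R'/x'^n$ is a finite $R$-module, so it is unchanged when we replace $R'$ by its completion $\widehat{R'}$.

Thus $(R,x)$ and $(\widehat{R'},x')$ give the same topological rings $\mathcal O/f^n$. They therefore give the same groups $\mathbf K_n$ and the same space $S_D$. With $r$ as in Lemma 3.1, they also give the same module $W=f^{-r}\mathfrak g(\mathcal O)/f^r\mathfrak g(\mathcal O)$ and the same submodules $W_P=L_P/f^rL_o$.

Let $Z,Z'\subset W$ be the compact open subgroups $M(f^{-r}L_o,f^rL_o)$, formed over $R$ and over $\widehat{R'}$ respectively. Since $M(L_P,f^rL_o)=Z\cap W_P$, we have
$$j(k;o,P)=\frac{j(k;L_o,f^rL_o)}{[\,k(Z\cap W_P):Z\cap W_{kP}\,]}.$$
The cocycle $j'$ of $\widehat{R'}$ is given by the same formula with $Z'$ in place of $Z$. The numerator is unchanged, by (J4).

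Put $\psi(P)=[Z\cap W_P:Z'\cap W_P]$. Then
$$j(k;o,P)=j'(k;o,P)\,\frac{\psi(kP)}{\psi(P)}.$$
The function $\psi$ is $G(R)$-invariant, hence locally constant, and it is bounded by $[Z:Z\cap Z']$.

Let $m'$ be a critical measure for $\widehat{R'}$. It is finite by §5.1. Then $\psi^{1/2}m'$ is a finite critical measure for $R$. This proves Theorem 5.1. ∎

## 6. The operators

From now on $G(F)$ acts diagonally again. Let $D$ be prime to $h$, and choose $\Sigma$ to contain no prime dividing $h$. Then $d$ is a non-zero-divisor in $A=R/(h)$, so there is a reduction map $G(R[1/d])\to G(Q)$, written $\gamma\mapsto\bar\gamma$.

Suppose that $P\in\mathcal B$ agrees with $o$ outside $\Sigma$. Then $P=\gamma o$ with $\gamma\in G(R[1/d])$, and we put
$$[P]=e*\delta_{\bar\gamma}*e\in\mathcal H(G,A).$$

On $S_D$ this function is $G(R)$-invariant, hence locally constant. It takes only finitely many values there. Indeed, in a faithful representation the entries of $\gamma^{\pm1}$ lie in $d^{-r}R$ for a fixed $r$, so $\bar\gamma$ stays in a compact set. Define
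$$T_D=\int_{S_D}[P]\,dm_D(P).\tag{6.1}$$

**Proof of Theorem A(1).** The map $G(R)\to G(A)$ is onto, so it sends the Haar probability measure to $e$. For $P=\gamma o\in S_D$, the $G(R)$-invariance of $m_{D'}$ gives
$$[P]*T_{D'}=\int_{S_{D'}}\int_{G(R)}[\gamma yP']\,dy\,dm_{D'}(P')=\int_{S_{D'}}[\gamma P']\,dm_{D'}(P')=\int[P']\,dm_{D',P}(P').$$
Integrate against $m_D$, and apply Proposition 4.3 and Theorem 5.1. ∎

**Proof of Theorem A(3).** Let $x=(f)$ be regular and prime to $h$. Then $A/fA$ is a quotient of the discrete valuation ring $R/x$, of some finite length $\nu$. For $y\in\mathrm{SL}_2(A)$, let $v(y)\in\{0,\dots,\nu\}$ be the valuation of $y_{21}$ in $A/fA$.

Let $\theta_z$ be the probability measure on $\mathrm{SL}_2(A)$ whose density is proportional to
$$q^{-(z-1)v(y)}\quad\text{if }v(y)<\nu,\qquad\qquad q^{-(z-1)\nu}\,\frac{1-q^{-1}}{1-q^{-z}}\quad\text{if }v(y)=\nu .$$
These numbers are the averages of $|y_{21}|_x^{z-1}$ over the fibres of $\mathrm{SL}_2(R)\to\mathrm{SL}_2(A)$. So Corollary 5.3 gives
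$$T_{\lambda\cdot x}=e*(\varphi_{a_1})_*\theta_{z_1}*\cdots*(\varphi_{a_\ell})_*\theta_{z_\ell}*\delta_{\dot\omega}*e,\qquad z_i=\langle\rho,\beta_i^\vee\rangle .\tag{6.2}$$
Here $\varphi_{a_i}$ and $\dot\omega$ are formed using the image of $f$ in $A$.

The right side involves only $A$, that image, and $\lambda$. The left side does not depend on the generator of $x$, and units of $A$ lift to units of $R$. So only the ideal $fA$ matters.

If $\lambda$ is minuscule, $S_{\lambda\cdot x}$ is the set of $\kappa_x$-points of a partial flag variety. The group $G(R)$ acts transitively on it, by the Iwasawa decomposition. Hence $T_{\lambda\cdot x}=e*\delta_{\lambda(f)}*e$. ∎

## 7. Adjoints: proof of Theorem A(2)

Let $P'\in S_D(P)$, so that $P\in S_{D^*}(P')$. Let $w(P,P')$ be the $m_{D,P}$-measure of the orbit of $P'$ under the stabilizer of $P$ in $G(F)$. Define $w(P',P)$ in the same way using $m_{D^*,P'}$. Then
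$$T_D=\sum_\gamma w(o,\gamma o)\;e*\delta_{\bar\gamma}*e,\qquad T_{D^*}=\sum_\gamma w(\gamma o,o)\;e*\delta_{\bar\gamma^{-1}}*e,$$
where $\gamma$ runs over the $G(R)$-double cosets in $G(F)$ with $\gamma o\in S_D$. Both families of weights sum to one. So it suffices to prove that $w(P,P')/w(P',P)$ is constant.

Put $P_0=o$, $P_1=\tau o$ and $L_i=L_{P_i}$. Every pair $(P,P')$ has the form $(gP_0,gP_1)$ with $g\in\mathbf G$. We write $\sim$ for equality up to a factor independent of $g$.

For large $n$, the groups
$$N^0=N_n,\qquad N^1=\tau N_n\tau^{-1},\qquad N^{01}=N^0\cap N^1$$
are normal in $\mathbf K^D$ and contain $N_{2n}$. Put $\Delta_g=g^{-1}G(F)g\cap\mathbf K^D$. Its images in $\mathbf K^D/N^0$, $\mathbf K^D/N^1$ and $\mathbf K^D/N^{01}$ are compact open subgroups. Let $v_0(g)$, $v_1(g)$ and $v_{01}(g)$ be their volumes for fixed left Haar measures.

**Step 1.** We claim that
$$w(gP_0,gP_1)\sim\frac{j(g;P_0,P_1)^{1/2}}{v_0(g)},\qquad w(gP_1,gP_0)\sim\frac{j(g;P_0,P_1)^{-1/2}}{v_1(g)}.\tag{7.1}$$
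The second formula is the first one for $D^*$, transported by $\tau\dot w_0$. All terms are left $G(F)$-invariant in $g$, so in the first formula we may assume $g\in\mathbf K$.

The group $\mathbf K_n$ is unimodular. Indeed, its modular character is trivial on the centre and on the root subgroups, and these generate a subgroup containing a power of every element of the torus.

Since $m_D$ is critical, for a suitable Haar measure $dk$ we have
$$\int_{\mathbf K_n}\phi(k)\,j(k;P_0,P_1)^{1/2}\,dk=\int_{S_D}\int_{\mathbf K^D/N^0}\phi(kk')\,dk'\,dm_D(kP_1).$$
This holds because the two sides define measures on $\mathbf K_n$ with the same Jacobian under left translation.

Take $\phi$ to be the indicator function of $G(R/d^n)\,g$. By (J3) and unimodularity, the left side is $\sim j(g;P_0,P_1)^{1/2}$. The right side is $w(gP_0,gP_1)\,v_0(g)$. This proves (7.1).

**Step 2.** For $i=0,1$, let $u_i(g)$ be the volume of the image of $\Delta_g\cap N^i$ in $N^i/N^{01}$. Then $v_{01}\sim v_0u_0\sim v_1u_1$.

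Smoothness of $G$ gives a $\mathbf K$-equivariant isomorphism $N_n/N_{2n}\cong L_0/d^nL_0$. It takes the image of $G(R)\cap N_n$ onto the image of $\mathfrak g(R)$. By (S2), it induces an isomorphism
$$N^0/N^{01}\cong L_0/(L_0\cap L_1).$$
Under this isomorphism the image of $\Delta_g\cap N^0$ is $g^{-1}M\big(gL_0,\,g(L_0\cap L_1)\big)$. This is clear for $g\in\mathbf K$, and both subgroups are left $G(F)$-invariant in $g$.

Hence $u_0(g)\sim j(g;L_0,L_0\cap L_1)^{-1}$. By symmetry, $u_1(g)\sim j(g;L_1,L_0\cap L_1)^{-1}$. Therefore
$$\frac{v_0(g)}{v_1(g)}\sim\frac{u_1(g)}{u_0(g)}\sim j(g;P_0,P_1).$$
Together with (7.1), this gives $w(gP_0,gP_1)\sim w(gP_1,gP_0)$. ∎

In particular, the $T_D$ act as commuting normal contractions in every unitary representation of $G(Q)$.

## 8. Comparison with the small Hecke algebra: proof of Theorem A(4)

Let $R=O[[t]]$ and $h=\varpi^N$. After a change of coordinate we may assume $a=0$, so that $x=(t)$. Then $R_x/x^n=K[t]/t^n$, and $S_{\lambda\cdot x}$ is the set $\mathrm{Gr}_\lambda(K)$ of $K$-points of the Schubert cell in the affine Grassmannian.

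Write $P\in S_{\lambda\cdot x}$ as $\gamma o$ with $\gamma\in G(R[1/t])=G(O((t)))$. Then $\gamma$ represents the unique $O$-point of the affine Grassmannian extending $P$, and $\bar\gamma$ represents its reduction modulo $\varpi^N$.

We recall the definition of the generator from [BKP, §§3.3–3.6]; see also [BK2, §5.2]. Let $\mathcal D$ be the determinant line bundle of the adjoint representation, with fibres
$$\mathcal D_P=\det(L_o/t^rL_o)\otimes\det(L_P/t^rL_o)^{-1}\qquad(r\gg0).$$
The critical line bundle satisfies $\mathcal L_{crit}^{\otimes2}=\mathcal D^{-1}$. Up to a constant line, its restriction to $\mathrm{Gr}_\lambda$ is $G[[t]]$-equivariantly isomorphic to the canonical bundle.

The $O$-structure trivializes $|\mathcal L_{crit}|=|\mathcal D|^{-1/2}$. This trivialization defines a smooth positive measure $\mu$ on $\mathrm{Gr}_\lambda(K)$, up to a scalar. The generator of the small Hecke algebra is the image of $\mu$ under reduction, that is, $\int[P]\,d\mu(P)$.

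Only $|\mathcal D|^{-1/2}$ enters this description. So it makes sense for every $G$, whether or not $\mathcal D$ has an algebraic square root.

The $O$-structure on $\mathcal D_P$ is given by the free $O$-modules
$$\mathfrak g(R)/t^r\mathfrak g(R)=M(L_o,t^rL_o)\qquad\text{and}\qquad\gamma\mathfrak g(R)/t^r\mathfrak g(R)=M(L_P,t^rL_o).$$
The volume ratio of two $O$-lattices is the absolute value of the determinant relating their bases. Hence $k\in G(K[[t]])$ sends an integral generator of $\mathcal D_P$ to $c$ times an integral generator of $\mathcal D_{kP}$, where $|c|=j(k;o,P)$.

On $\mathrm{Gr}_\lambda$, the bundle $\mathcal D$ is the square of the determinant of the tangent bundle. So $k$ has Jacobian $j(k;o,P)^{1/2}$ for $\mu$. Thus $\mu$ is critical, and Proposition 4.1 shows that it is proportional to $m_{\lambda\cdot x}$. ∎

This completes the proof of Theorem A. Corollary B follows, since both small Hecke algebras are generated by families of operators $T_D$ that are stable under $D\mapsto D^*$.

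## 9. Proof of Proposition C

Suppose that $A=R/(h)$. Any lift to $R$ of a non-zero-divisor $f\in\mathfrak n\setminus\mathfrak n^2$ generates a regular prime not dividing $h$. So the $E_f$ commute, by Theorem A(1) and A(3).

If $\dim\mathfrak n/\mathfrak n^2\le2$, Cohen's structure theorem presents $A$ as a quotient of a complete two-dimensional regular local ring. The kernel is unmixed of height one, hence principal. So $A$ has the form $R/(h)$.

It remains to show that commutativity fails when $\dim\mathfrak n/\mathfrak n^2\ge3$. By prime avoidance, there are $f,g,c\in\mathfrak n$ that are linearly independent modulo $\mathfrak n^2$, with $f$ and $g$ non-zero-divisors. The matrix
$$M=\begin{pmatrix}f&c\\0&g\end{pmatrix}=\begin{pmatrix}1&0\\0&g\end{pmatrix}\begin{pmatrix}1&c\\0&1\end{pmatrix}\begin{pmatrix}f&0\\0&1\end{pmatrix}$$
lies in the support of $E_g*E_f$.

Every matrix in the support of $E_f*E_g$ sends some unimodular vector into $gA^2$. But $fa+cb\in gA$ forces $a,b\in\mathfrak n$, so $M$ sends no unimodular vector $(a,b)$ into $gA^2$. Hence $E_f*E_g\ne E_g*E_f$. ∎
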